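\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\EE}{\mathbb E}
\newcommand{\CA}{\mathcal A}\newcommand{\CL}{\mathcal L}\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}\newcommand{\CU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}\newcommand{\fd}{\mathfrak d}\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}\newcommand{\fW}{\mathfrak W}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Li}{Li}\DeclareMathOperator{\Log}{Log}
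\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Iterated integrals over rings of $S$-integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goncharov conjectured that iterated integrals on the line account for all mixed Tate motives over a number field. Kupers, Rudenko and Sierra recently proved this, without control over ramification. We prove the integral refinement conjectured by Dan-Cohen: for every number field and every $n$, any finite set of primes lies in a finite set $S$ such that the framed mixed Tate motives over $\CO_S$ of weight at most $n$ are spanned by iterated integrals whose points differ by $S$-units. We also bound the depth of the integrals needed.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Let $F$ be a number field with ring of integers $\CO$, and let $S$ be a finite set of its prime ideals. In weight one, the framed mixed Tate motives over $\CO_S$ are spanned by the logarithms
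$$\log x,\qquad x\in\CO_S^\times .$$
In weight two, the natural candidates are the dilogarithms
$$\Li_2(x),\qquad x\in\CO_S^\times,\quad 1-x\in\CO_S^\times ,$$
and there may be too few of them. For $F=\Q$ and $S=\{3,5\}$ there is an indecomposable motive of weight two but no such $x$. One can enlarge $S$ to gain solutions, but each new prime brings new motives, and it is not clear that the process ever stops.

In higher weight one uses Goncharov's motivic versions \cite{Go2} of the integrals
$$I(a_0;a_1,\dots,a_w;a_{w+1})=\int_{a_0}^{a_{w+1}}\frac{dt}{t-a_1}\circ\dots\circ\frac{dt}{t-a_w},\qquad a_i\in F .$$
Call such an integral \emph{$S$-integral} if every non-zero difference $a_i-a_j$ is an $S$-unit. It then belongs to the graded Hopf algebra $\CA(S)=\bigoplus_w\CA_w(S)$ of framed mixed Tate motives over $\CO_S$ \cite{DG}. Continuing his work with Wewers \cite{DW}, Dan-Cohen \cite{DC} proposed the following ``exhaustion'' conjecture. It is one of the hypotheses under which his algorithm for the unit equation halts.

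\begin{conj}
For every $n$ and every finite set $S_0$ of primes of $F$, there is a finite $S\supset S_0$ such that $\CA_w(S)$ is spanned by $S$-integral iterated integrals for all $w\le n$.
\end{conj}

Spanning in all weights is known for a few small rings, such as $\Z[1/2]$ (Deligne \cite{De}) and $\Z$ (Brown \cite{Br}). Computations in low weight can be found in \cite{DW} and \cite{CD}. For the field $F$ itself, spanning is Goncharov's universality conjecture \cite{Go1}, proved by Kupers, Rudenko and Sierra \cite{KRS}. Their theorem expresses the motives over $\CO_S$ by integrals over some larger ring, so it leaves open the difficulty described above.

We prove the conjecture for every $F$ and $n$ (Theorem \ref{main}). For $S$ one can take all primes of norm at most $y$, with at most $(\log y)^C$ exceptions.

The method has a parallel in Gangl's proof of a family of $4$-logarithm equations \cite[\S6]{Ga}, which rests on Zagier's criterion \cite{Za}. Gangl factors both an argument $x$ and $1-x$, and writes the factors additively, so that the symbol becomes a polynomial in long sums. He then exploits coefficients whose partial sums are constant. Our factors will be prime elements of $\CO$. A polynomial of small degree in a long sum involves only a few summands at a time. We construct signed coefficients, supported on $S$-integral configurations, whose partial sums are nearly constant when a few factors are held fixed. As far as such a polynomial can tell, the factors are then unconstrained.

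Several ingredients are borrowed. Zagier \cite{Za} already used the abundance of solutions of the unit equation \cite{EST} to produce relations between polylogarithm values. Smooth solutions of $a+b=c$ are counted in \cite{LS} and \cite{Ha}. Our count uses Vinogradov's bilinear sums, Linnik's way of bounding exceptional characters by the large sieve, and a sifted model for the primes as in \cite{TT}. The last step uses Hoeffding's decomposition \cite{Ho}. The integrals that lead from depth one to higher depth are those used by Charlton, Gangl, Radchenko and Rudenko \cite{CGRR} over quadratically closed fields.

In \S2 we state an independence theorem for $S$-integral configurations which makes no reference to motives. We apply it to classical polylogarithms in \S3 and deduce the conjecture in \S4. The proof of the independence theorem occupies \S5.

\section{A general independence statement}

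\subsection{}
Let $d=[F:\Q]$ and $F_\infty=F\otimes\R=\prod_vF_v$, where $v$ runs over the $r$ infinite places. Write $N$ for the absolute norm, and put
$$\Log x=\big([F_v:\R]\log|x_v|\big)_v\in\R^r,\qquad V_S=\CO_S^\times\otimes\R .$$
Fix $m\ge1$. An \emph{edge} is a pair $e=(i,j)$ with $0\le i<j\le m+1$, and $E$ is the number of edges. For $a=(a_0,\dots,a_{m+1})\in F_\infty^{m+2}$ put $a_e=a_j-a_i$. Let $\CU$ be the set of \emph{configurations}, meaning those $a$ for which every $a_e$ is invertible. A configuration is \emph{$S$-integral} if $a\in F^{m+2}$ and every $a_e$ is an $S$-unit. On $\CU$ we have the functions
$$x_i=\frac{a_{i+1}-a_0}{a_i-a_0}\quad(1\le i\le m),\qquad s(a)=(\Log a_e)_e\in\R^{rE}.$$

Let $(f_i)$ be a finite family of smooth real functions on $\CU$ depending only on $x_1,\dots,x_m$. We call it \emph{independent over the logarithms} if the products $f_i\,s^\beta$, with $\beta$ running over all multi-indices, are linearly independent over $\R$.

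\begin{thm}\label{indep}
Fix such a family, an integer $l\ge1$ and a finite set $S_0$ of primes. There is a constant $C$ such that, for every large $y$, one can remove at most $(\log y)^C$ primes from $\{\fp:N\fp\le y\}$ to obtain a set $S\supset S_0$ with the following property.

Let $P_i(X_1,Y_1,\dots,X_m,Y_m)$ be real polynomials on $V_S^{2m}$ of total degree at most $l$, and of degree at most $1$ in each of $Y_1,\dots,Y_m$. Suppose that
\begin{equation}\label{rel}
\sum_if_i(a)\,P_i(x_1,1-x_1,\dots,x_m,1-x_m)=0
\end{equation}
for every $S$-integral configuration $a$. Then all the $P_i$ are zero.
\end{thm}

Some restriction on the degree in $Y$ is necessary, since $v(x)\,v(1-x)\,\big(v(x)-v(1-x)\big)=0$ for every valuation $v$.

\subsection{}
We shall apply this to Zagier's one-valued polylogarithms
$$\CL_w(z)=\Re_w\Big(\sum_{j=0}^{w-1}\frac{2^jB_j}{j!}\log^j|z|\,\Li_{w-j}(z)\Big),\qquad w\ge2 .$$
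Here the $B_j$ are the Bernoulli numbers, and $\Re_w$ is $\mathrm{Re}$ for odd $w$ and $\mathrm{Im}$ for even $w$. Call a pair $(w,v)$ \emph{admissible} if $w\ge2$ and either $w$ is odd or $v$ is complex. Let $\mathcal F_n$ consist of the constant $1$ and the functions $x\mapsto\CL_w(x_v)$, for admissible $(w,v)$ with $w\le n$.

\begin{lem}\label{funcs}
The functions $f^{(1)}(x_1)\cdots f^{(m)}(x_m)$, with $f^{(i)}\in\mathcal F_n$, are independent over the logarithms.
\end{lem}

\begin{proof}
Put $b=a_1-a_0$. An invertible linear substitution turns $s(a)$ into the collection $\Log b$, $\Log x_i$, $\Log(1-x_i\cdots x_j)$ $(i\le j)$. Work near $b=1$, $x_i=1/2$, and complexify. Then $\sigma b$ and the $\sigma x_i$, for $\sigma:F\to\C$, become independent complex variables.

The germs $\log z,\Li_1(z),\Li_2(z),\dots$ are algebraically independent. Indeed, iterated integration embeds the shuffle algebra on two letters \cite{Ch}, and these germs correspond to distinct Lyndon words. Hence the germs $\log\sigma b$, $\log\sigma x_i$, $\Li_w(\sigma x_i)$ are algebraically independent. They remain so when we adjoin the $\log(1-\sigma(x_i\cdots x_j))$ with $i<j$, because the monodromy around the divisor of such a function adds $2\pi i$ to it and fixes all the others.

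Let $\sigma$ induce $v$. For admissible $(w,v)$, the function $\CL_w(x_v)$ is a non-zero linear combination of $\Li_w(\sigma x)$ and $\Li_w(\bar\sigma x)$, plus a polynomial in germs of lower weight. So the $\CL_w(x_{i,v})$ and the coordinates of $s$ are algebraically independent.
\end{proof}

\section{Classical polylogarithms}

\subsection{Around the motivic Hopf algebra}
Write $\CA=\CA(S)$. This is a connected graded commutative Hopf algebra over $\Q$, of finite dimension in each weight. Let $\fg=\bigoplus_{w\ge1}\fg_w$ be its real Lie algebra, so that $\fg_w$ consists of the linear maps $\CA_w\to\R$ which kill products. From now on, $\log x$ and $\Li_w(x)=-I(0;1,0,\dots,0;x)$ denote elements of $\CA$. We use three known facts.

\begin{enumerate}
\item One has $\CA_1=\CO_S^\times\otimes\Q$. The primitive elements of weight $w\ge2$ form $K_{2w-1}(F)\otimes\Q$ \cite{DG}.
\item For admissible $(w,v)$ there is a real period $\sigma_{w,v}\in\fg_w$ with $\sigma_{w,v}(\Li_w(x))=\CL_w(x_v)$. On $K_{2w-1}(F)$ it is a non-zero multiple of the regulator at $v$ \cite{BD}. These regulators form a basis of the real dual of $K_{2w-1}(F)$ \cite{Bo}, \cite{Bu}.
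\item Iterated integrals satisfy the shuffle and path composition formulas, and
\begin{equation}\label{cop}
\Delta I(a_0;a_1,\dots,a_w;a_{w+1})=\sum I(a_0;a_{i_1},\dots,a_{i_t};a_{w+1})\otimes\prod_{j=0}^{t}I(a_{i_j};a_{i_j+1},\dots,a_{i_{j+1}-1};a_{i_{j+1}}),
\end{equation}
summed over $0=i_0<i_1<\dots<i_{t+1}=w+1$ \cite{Go2}.
\end{enumerate}
By (1) and (2), the Lie algebra $\fg$ is generated by $\fg_1=V_S^*$ and the $\sigma_{w,v}$.

The quotient Hopf algebra $\bar\CA=\CA/\CA_1\CA$ has Lie algebra $\fn=\bigoplus_{w\ge2}\fg_w$. Let $\CP$ be its space of primitive elements. The graded real dual of $\CP$ is $\fn^{\rm ab}=\fn/[\fn,\fn]$. When $x$ and $1-x$ are $S$-units, \eqref{cop} gives
\begin{equation}\label{copLi}
\Delta\Li_w(x)=1\otimes\Li_w(x)+\sum_{j=0}^{w-1}\Li_{w-j}(x)\otimes\frac{\log^jx}{j!} .
\end{equation}
Thus $\ell(x)=\Li_2(x)+\dots+\Li_n(x)$ defines an element of $\CP_{\le n}$.

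\subsection{Relating primitive elements and polynomials}

\begin{prop}\label{span}
Let $n\ge2$. Take $S$ from Theorem \ref{indep}, applied with $m=n$, $l=n^2$ and the functions of Lemma \ref{funcs}. Then for each $m\le n$ the tensors $\ell(x_1)\otimes\dots\otimes\ell(x_m)$ attached to $S$-integral configurations span $\CP_{\le n}^{\otimes m}$.
\end{prop}

\begin{proof}
Write $V=V_S$. The rule $\varphi\cdot Z=[Z,\varphi]$ makes $\fn^{\rm ab}$ a module over $\Sym V^*$. It is generated by the $\sigma_{w,v}$ and the brackets $[\varphi,\varphi']$ with $\varphi,\varphi'\in V^*$. So every $Z\in\fn^{\rm ab}_{\le n}$ can be written as
$$Z=\sum_{w,v}P_{w,v}\cdot\sigma_{w,v}+\sum_jR_j\cdot[\varphi_j,\varphi_j'],\qquad P_{w,v},R_j\in\Sym V^* .$$
Choose these expressions linearly in $Z$ and compatibly with the weight. By \eqref{copLi} and $\Li_1(x)=-\log(1-x)$, we have
$$Z(\ell(x))=\sum_{w,v}P_{w,v}(x)\,\CL_w(x_v)+P_0(x,1-x),$$
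where
$$P_0(X,Y)=\sum_jR_j(X)\big(\varphi_j(X)\varphi_j'(Y)-\varphi_j'(X)\varphi_j(Y)\big).$$
All these polynomials have degree at most $n$.

The linear map $\iota:Z\mapsto(P_0,(P_{w,v}))$ is injective. To see this, note that $P_0$ is the Koszul differential of $\sum_jR_j\otimes(\varphi_j\wedge\varphi_j')$. If $P_0=0$, this element comes from $\Sym V^*\otimes\bigwedge^3V^*$, by exactness of the Koszul complex. Its image in $\fn^{\rm ab}$ is then zero by the Jacobi identity.

Suppose that $Z\in(\fn^{\rm ab}_{\le n})^{\otimes m}$ kills all the tensors in question. If $m=n$, then $\iota^{\otimes n}Z$ is a family of polynomials satisfying \eqref{rel}. It vanishes by Theorem \ref{indep}, and so $Z=0$. If $m<n$, tensor $Z$ with $n-m$ non-zero elements of $\fn^{\rm ab}_{\le n}$ and apply the case $m=n$.
\end{proof}

\section{An exhaustion theorem}

\subsection{}
Let $\Delta^{(m)}:\bar\CA_{>0}\to\bar\CA_{>0}^{\otimes m}$ be the iterated reduced coproduct, with $\Delta^{(1)}$ the identity. Put $\mathcal C_m=\ker\Delta^{(m+1)}$. These spaces exhaust $\bar\CA_{>0}$, and $\mathcal C_1=\CP$. By coassociativity, $\Delta^{(m)}$ embeds $\mathcal C_m/\mathcal C_{m-1}$ in $\CP^{\otimes m}$.

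\begin{thm}\label{main}
Let $F$ be a number field, $S_0$ a finite set of primes, and $n\ge2$. There is a constant $C$ such that, for every large $y$, one can remove at most $(\log y)^C$ primes from $\{\fp:N\fp\le y\}$ to obtain a set $S\supset S_0$ with the following properties for all $w\le n$.
\begin{enumerate}
\item[(a)] The space $\CA_w(S)$ is spanned over $\Q$ by the integrals of weight $w$
$$I(0;0,\dots,0,b_1,\dots,b_m;b_{m+1}),\qquad m\ge0,$$
in which all $b_i$ and all $b_i-b_j$ $(i\ne j)$ are $S$-units.
\item[(b)] For $w\ge2$ and $m_0\ge1$, the images in $\bar\CA$ of those with $m\le m_0$ span the weight $w$ part of $\mathcal C_{m_0}$. In particular, $\CP_w$ is spanned by the $\Li_w(x)$ with $x,1-x\in\CO_S^\times$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $S$ as in Proposition \ref{span}. Writing $0^j$ for a string of $j$ zeros, form the series
$$J(b_1,\dots,b_{m+1})=\sum_{j\ge0}I(0;0^j,b_1,\dots,b_m;b_{m+1}).$$
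In $\bar\CA$ we have $J(b)=\exp(\log b)=1$. Shuffling with $I(0;0;b')=\log b'$ shows that, again in $\bar\CA$,
$$J(b,b')=\sum_{w\ge2}(-1)^w\Li_w(b'/b).$$
We assert that
\begin{equation}\label{decon}
\Delta^{(m)}J(b_1,\dots,b_{m+1})=J(b_m,b_{m+1})\otimes\dots\otimes J(b_1,b_2).
\end{equation}
The factors on the right are primitive, so this also shows that the components of $J(b_1,\dots,b_{m+1})$ lie in $\mathcal C_m$.

We use induction on $m$. Since $I(0;0^j;0)=0$ for $j>0$, the zeros retained in a left factor of \eqref{cop} must form an initial string. So the reduced coproduct of $J$ in $\bar\CA$ is a sum over the proper non-empty subsets $K\subset\{1,\dots,m\}$, with left factor $J((b_i)_{i\in K},b_{m+1})$. By induction, $\Delta^{(m-1)}$ kills this factor unless $K$ omits just one index $i$. If $i>1$, the right factor is $I(b_{i-1};b_i;b_{i+1})$, which has weight one and vanishes in $\bar\CA$. If $i=1$, it is $J(b_1,b_2)$. This proves \eqref{decon}.

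By Proposition \ref{span}, the weight $w$ components of the tensors \eqref{decon} span the weight $w$ part of $\CP^{\otimes m}$. Hence the components of the $J$'s span $\mathcal C_m/\mathcal C_{m-1}$ in weight $w$. This gives (b).

For (a), let $\mathcal J\subset\CA$ be the span of all the integrals in the statement. Scaling by an $S$-unit $\lambda$ changes the tangential base point at $0$, and path composition gives
$$J(\lambda b_1,\dots,\lambda b_{m+1})=\exp(\log\lambda)\,J(b_1,\dots,b_{m+1})$$
in $\CA$. Replace $\lambda$ by $\lambda^t$, $t\in\Z$, and take the coefficient of $t$ in each weight. This shows that $\CA_1\mathcal J\subset\mathcal J$. By (b) we have $\CA_w=\mathcal J_w+\CA_1\CA_{w-1}$ for $1\le w\le n$, so (a) follows by induction on $w$.
\end{proof}

\subsection{Remark}
Letting $S_0$ grow gives the corresponding statements over $F$. Part (a) then recovers the universality theorem of \cite{KRS}, which we have not used, and the case $m_0=1$ of (b) contains the spanning assertion of Zagier's conjecture \cite{Za}. The point of Theorem \ref{main} is that one finite set of primes suffices for its own motives.

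The removed primes divide conductors of characters which correlate with the primes, and the generalized Riemann hypothesis would exclude such characters. We do not prove that $S$ can be taken to consist of \emph{all} primes up to a bound, which is the form used over $\Q$ in \cite{CD}.

\section{A proof of Theorem \ref{indep}}

Put $L=\log y$, and enlarge $S_0$ to contain all primes of norm at most $m+1$. We shall choose parameters $k,B,D,A$, in this order, and then take $y$ large. Implied constants may depend on these parameters and on the data of the theorem, except where we say otherwise. They never depend on $y$ or on the $P_i$. We write $O(L^{-\infty})$ for a quantity smaller than every fixed negative power of $L$.

Steps 0--2 construct $S$ and reduce the theorem to a statement about independent random primes. The partial sums of our coefficients are computed in Claim \ref{claim}, and step 5 concludes.

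\medskip\noindent
{\bf Part I: Reformulations.} 0. \emph{Lattice points.} Normalize the measure $dx$ on $F_\infty$ so that $\CO$ has covolume $1$. Put $\ee(x)=\exp(2\pi i\Tr x)$, and write $\fa^\vee$ for the trace dual of a fractional ideal $\fa$.

For $X\in F_\infty^\times$, the lattice $X^{-1}\fa$ has covolume $\rho^d$, where $\rho=(N\fa/NX)^{1/d}$. Its non-zero vectors have norm at least $\rho^d$, and hence length $\gg\rho$. By Minkowski's second theorem it has a basis of vectors of length $\asymp\rho$; we call such a basis \emph{reduced}. Let $G$ be a Lipschitz function on $F_\infty^t$ with support in a fixed compact set. For $\rho\le1$ it follows that
\begin{equation}\label{latt}
\sum_{u\in u_0+\fa^{\oplus t}}G(u/X)=\rho^{-dt}\Big(\int G+O\big(\rho\|G\|_{\rm Lip}\big)\Big).
\end{equation}

We also need a sifted version. Let $\fW$ be the product of the primes of norm at most $\exp(L^{1/4})$, and put $\kappa=\prod_{\fp\mid\fW}(1-1/N\fp)\gg1/L$. Suppose that $\fa$ and $u_0$ are integral, that $NX\ge yN\fa$, and that $\|G\|_{\rm Lip}\le L^{O(1)}$. For each $\fp\mid\fW$ not dividing $\fa$, forbid a proportion $\delta_\fp\ll1/N\fp$ of the classes in $(\CO/\fp)^t$. Then the sum in \eqref{latt} over the remaining points equals
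\begin{equation}\label{sieve}
\rho^{-dt}\Big(\prod_\fp(1-\delta_\fp)\int G+O(L^{-\infty})\Big).
\end{equation}
This is Brun's pure sieve. Truncate the inclusion--exclusion sum to the $\fd\mid\fW$ with fewer than $j=\lceil L^{1/2}\rceil$ prime factors. By Bonferroni's inequalities, the pointwise error is bounded by the sum of the terms with exactly $j$ factors. All these $\fd$ have norm $y^{o(1)}$, so \eqref{latt} applies to $\fa\fd$. The truncation errors are then at most $\rho^{-dt}L^{O(1)}2^{-j}\prod(1+2\delta_\fp)$, which is acceptable.

\smallskip
1. \emph{Twists.} In this step $S$ is any set with $S_0\subset S\subset\{N\fp\le y\}$. Let $h$ be the class number, and choose generators $\varpi_\fp$ of $\fp^h$ with $|\Log\varpi_\fp|\ll\log N\fp$. Together with a system of fundamental units, they form a basis of $V_S$.

Suppose that \eqref{rel} holds with $P_1\ne0$, and let $P$ be the top homogeneous part of $P_1$. Choose a monomial occurring in $P$. Let $T\subset S$ consist of the primes involved in this monomial and those of norm at most $m+1$. Then $\#T=O(1)$, and $P$ is non-zero on $V_T^{2m}$.

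A non-zero polynomial of degree at most $1$ in the coordinate $Y_{i,\fp}$ cannot vanish under both of the substitutions $Y_{i,\fp}=0$ and $Y_{i,\fp}=X_{i,\fp}$. Making a suitable substitution for each $(i,\fp)$ in turn, we obtain a subspace $V'\subset V_T^{2m}$ on which $P\ne0$. Its coordinates are the $X_{i,\fp}$ and the unit coordinates of the $X_i$ and $Y_i$. Consider the grid in $V'$ on which the unit coordinates lie in $\{0,\dots,l\}$ and
$$X_{i,\fp}\in\pm(l+2)^i\{1,\dots,l+1\},$$
the sign being chosen so that $Y_{i,\fp}=\min(0,X_{i,\fp})$. On this grid no sum $X_{i,\fp}+\dots+X_{j,\fp}$ vanishes.

Regard the components $X_i,Y_i$ of a grid point as elements of $F^\times$. Put
$$\alpha_{0,1}=\prod_{\fp\in T}\varpi_\fp^{(l+2)^{m+1}},\qquad\alpha_{0,i+1}=X_i\,\alpha_{0,i},\qquad\alpha_{i,i+1}=Y_i\,\alpha_{0,i}\qquad(1\le i\le m).$$
For the remaining edges, let $\alpha_{i,j}$ be the product of powers of the $\varpi_\fp$ which generates the ideal $(\alpha_{0,i},\alpha_{0,j})$. We call $\alpha=(\alpha_e)$ a \emph{twist}. The $\alpha_e$ are $T$-units in $\CO$, with $v_\fp(\alpha_e)\ll1$ and $|\Log\alpha_e|\ll L$. These bounds, and the bound on $\#T$, depend only on $F,m,l$.

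At each $\fp\in T$ the $\alpha_{0,i}$ have distinct valuations. So the configuration $a=(0,\alpha_{0,1},\dots,\alpha_{0,m+1})$ satisfies
\begin{equation}\label{local}
v_\fp(a_e)=v_\fp(\alpha_e)\qquad\text{for all $e$ and all $\fp\in T$.}
\end{equation}
These congruence conditions therefore define a subset of $\CO^{m+2}$ of density $\delta_\alpha>0$.

It suffices to find one $\zeta\in V_S^{2m}$ such that
\begin{equation}\label{goal}
P_1\big((X,Y)+\zeta\big)=0\quad\text{at every point $(X,Y)$ of the grid.}
\end{equation}
For then the left side vanishes on all of $V'$, and so does its top homogeneous part $P|_{V'}$, which is a contradiction.

\smallskip
2. \emph{Random primes and the choice of $S$.} Define $t_0\in\R^r$ by $\Log y^{3/(4d)}=Lt_0$. For each edge fix a smooth, compactly supported probability density $\gamma_e$ on $\R^r$, symmetric about $t_0$. We require that the map $t\mapsto\sum_vt_v$ send the supports to pairwise disjoint subsets of $(\frac12,1)$. Let $d^\times x=c\,dx/Nx$ be the Haar measure on $F_\infty^\times$ whose image under $\Log$ is Lebesgue measure. Put
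$$d\lambda_e=L^{-r}\gamma_e(\Log x/L)\,d^\times x .$$
Let $\pi_e^0$ be the probability measure on prime elements $z\in\CO$ whose masses are proportional to $\gamma_e(\Log z/L)\log Nz/Nz$.

We use Mitsui's theorem \cite{Mi} in the form stated in \cite[\S1.2]{Ka}. Let $A'$ be fixed, let $\mathcal B$ be a convex open subset of the ball of radius $U$ in $F_\infty$, and suppose that $N\ff\le(\log U)^{A'}$ and that $u_0$ is prime to $\ff$. Then
$$\sum_{z\in\mathcal B\text{ prime},\ z\equiv u_0\,(\ff)}\log Nz=\frac{c_F\operatorname{vol}\mathcal B}{\phi(\ff)}+O\big(U^d\exp(-c'\sqrt{\log U})\big),$$
where $c_F,c'>0$ and $\phi$ is Euler's function. Cover the support of $\lambda_e$ by $O(L^r)$ multiplicative translates of a compact set. Multiply each by a unit to make its sizes at all places comparable, and cut it into $L^{O(1)}$ small cubes. Mitsui's theorem then gives
\begin{equation}\label{mits}
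\int\Theta(z)1_{z\equiv u_0\,(\ff)}\,d\pi_e^0=\frac1{\phi(\ff)}\int\Theta\,d\lambda_e+O(L^{-\infty})
\end{equation}
whenever $N\ff$ and the Lipschitz norm of $\Theta$ on the group $F_\infty^\times$ are at most $L^{O(1)}$.

The same computation gives $\pi_e^0(z)\ll L^{1-r}/Nz$. A prime ideal has $O(L^{r-1})$ generators in the support. So it has total mass $O(y^{-1/2})$, and a product of a fixed number $j$ of independent samples satisfies
\begin{equation}\label{point}
\Pr(z_1\cdots z_j=u)\ll L^{1-r}/Nu .
\end{equation}

Fix an integer $C_0=C_0(F,m,l)$ exceeding $\#T+4lE$ plus the number of prime factors of $\prod_e\alpha_e$, counted with multiplicity, for every twist. Put
$$Q=y^{2C_0+1},\qquad j_0=4(d+1)(2C_0+1).$$
Below, $\chi$ denotes a character of some $(\CO/\ff)^\times$, extended by zero, and $\eta$ denotes a unitary character of $F_\infty^\times$. We write $|\eta|$ for the norm of the derivative of $\eta$, and $\hat\pi(\chi\eta)=\int\chi\eta\,d\pi$.

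\begin{lem}\label{large}
Uniformly in $\eta$, we have $\sum_\chi|\hat\pi_e^0(\chi\eta)|^{2j_0}\ll L$, the sum being over primitive characters with conductor of norm at most $Q$.
\end{lem}

\begin{proof}
Choose a smooth $\Omega\ge0$, compactly supported in $\{\sum_vt_v>j_0/2\}$, and equal to $1$ on the support of $\gamma_e^{*j_0}$. Give functions on $\CO\setminus\{0\}$ the inner product with weight $\Omega(\Log u/L)/Nu$. Then $\hat\pi_e^0(\chi\eta)^{j_0}$ is the inner product of $\bar\chi$ with the function
$$u\mapsto Nu\,\Pr(z_1\cdots z_{j_0}=u)\,\eta(u),$$
whose squared norm is $O(L^{1-r})$ by \eqref{point}.

Apply \eqref{latt} to each piece of a partition of unity and to each residue class. This gives $\langle\chi,\chi\rangle\ll L^r$ and, for $\chi\ne\chi'$,
$$\langle\chi,\chi'\rangle\ll L^r\big(Q^2y^{-j_0/2}\big)^{1/d}=L^rQ^{-2}.$$
There are $O(Q^2)$ characters, so their Gram matrix has operator norm $O(L^r)$. The lemma follows.
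\end{proof}

Call a non-trivial character in Lemma \ref{large} \emph{exceptional} if $|\hat\pi_e^0(\chi\eta)|>L^{-A}$ for some $e$ and some $\eta$ with $|\eta|\le L^A$. On each component of the dual group of $F_\infty^\times$, the function $\eta\mapsto\hat\pi_e^0(\chi\eta)$ has Lipschitz constant $O(L)$. Applying the lemma on a net of $L^{O(1)}$ values of $\eta$, we see that there are at most $L^{O(1)}$ exceptional characters. Each conductor has $O(L)$ prime factors. We now define
$$S=S_0\cup\{\fp:N\fp\le y,\ \fp\text{ divides no exceptional conductor}\}.$$
This set omits at most $L^{O(1)}$ primes of norm at most $y$, as required. By \eqref{mits}, the norm of an exceptional conductor exceeds any fixed power of $L$ once $y$ is large.

Apply step 1 to this $S$. Let $\pi_e$ be $\pi_e^0$ conditioned on $(z)\in S\setminus T$. The two measures differ by $O(y^{-1/3})$ in total variation, and \eqref{mits} and \eqref{point} remain true for $\pi_e$.

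Let $z=(z_{e,j})$, with $1\le j\le k$, be independent random variables, $z_{e,j}$ having law $\pi_e$. We call the pairs $(e,j)$ \emph{slots}, and put $z_e=z_{e,1}\cdots z_{e,k}$. Let $\zeta(z)\in V_S^{2m}$ have components $z_{0,i+1}/z_{0,i}$ and $z_{i,i+1}/z_{0,i}$, for $1\le i\le m$, where the subscripts denote edges. Fix a grid point $(X,Y)$, with twist $\alpha$, and put
$$R_i(z)=P_i\big((X,Y)+\zeta(z)\big).$$
We shall show that every $R_i$ vanishes at every $z$ of positive probability. The law of $z$ does not depend on the grid point, so this will prove \eqref{goal}.

\medskip\noindent
{\bf Part II: Calculations.} 3. \emph{Exponential sums.} Put $g=k-2l$, and assume that $g>2j_0$. Let $p_e=\gamma_e^{*g}$. For non-zero $u\in\CO$ set
$$\nu_e(u)=c^{-1}L^r\,Nu\,\Pr(z_{e,1}\cdots z_{e,g}=u),\qquad\tilde\nu_e(u)=\kappa^{-1}1_{(u,\fW)=1}\,p_e(\Log u/L).$$
Both functions are $O(L)$. We extend them by zero to $F$.

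\begin{lem}\label{fourier}
Fix $B$, and take $A$ large enough. Let $\omega\in C_c^\infty(F_\infty^\times)$ be fixed. Let $\fq$ be a product of at most $C_0$ primes of $S$, let $u_0$ be prime to $\fq$, and suppose that $NX\ge y^{g/2}$. Then, uniformly in $\theta\in F_\infty$,
$$\sum_{u\equiv u_0\,(\fq)}\omega(u/X)\,\big(\nu_e(u)-\tilde\nu_e(u)\big)\,\ee(\theta u)\ll L^{-B}\,\frac{NX}{N\fq}.$$
\end{lem}

\begin{proof}
Call $\theta$ \emph{major} if $\theta=\theta_0+\theta_1$, where $|\theta_1X|\le L^D$ and $q\theta_0\in(\fq^2)^\vee$ for some positive integer $q\le L^D$.

(i) \emph{If $\theta$ is not major and $D$ is large, the sum with $\nu_e$ is small.} Write $u=u_1u_2$, where $u_1$ is the product of the first $\lfloor g/2\rfloor$ primes. Divide the sum into $O(L^r)$ ranges, in each of which $u_1/X_1$ and $u_2/X_2$ lie in a fixed compact subset of $F_\infty^\times$ and $X_1X_2=X$. Divide each range according to the $\phi(\fq)$ possible pairs of classes modulo $\fq$. Separate the variables in $\omega(u_1u_2/X)$ by Fourier inversion on $F_\infty^\times$.

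Put $U_i=(NX_i/N\fq)^{1/d}$. In a non-empty range we have $y^{1/d}\le U_i\le y^{O(1)}$. By \eqref{point}, it suffices to show that
\begin{equation}\label{bil}
\Big|\sum c_1(u_1)\,c_2(u_2)\,\ee(\theta u_1u_2)\Big|\le L^{-B-2}(U_1U_2)^d
\end{equation}
for one range and one pair of classes, whenever $|c_1|,|c_2|\le1$.

Suppose this fails. Take bases $(b_i)$ and $(b'_j)$ of $\fq$ such that $(b_i/X_1)$ and $(b'_j/X_2)$ are reduced. In the corresponding affine coordinates, $u_1$ and $u_2$ range over boxes with sides $O(U_1)$ and $O(U_2)$. Given $i$ and $j$, we can fix all other coordinates so as to leave a bilinear sum in two integer variables of size $\gg L^{-B-2}U_1U_2$. Its frequency is $\xi_{ij}=\Tr(\theta b_ib'_j)$.

If $\xi_{ij}$ is within $q^{-2}$ of a reduced fraction with denominator $q\le U_1U_2$, Vinogradov's estimate \cite[Ch.~13]{IK} bounds such a sum by
$$O\Big(L\,U_1U_2\Big(\frac1q+\frac1{U_1}+\frac1{U_2}+\frac q{U_1U_2}\Big)^{1/2}\Big).$$
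By Dirichlet's approximation theorem, there are therefore integers $1\le q_{ij}\le L^{O(1)}$ with $\|q_{ij}\xi_{ij}\|\le L^{O(1)}/(U_1U_2)$. Here $\|\cdot\|$ is the distance to $\Z$. Put $q=\prod q_{ij}$.

The vectors $b_ib'_j/X$ generate $X^{-1}\fq^2$, and have bounded coordinates in a reduced basis of this lattice. So the reduced basis consists of bounded integer combinations of them. On this basis, whose vectors have length $\asymp1/(U_1U_2)$, the form $\Tr(q\theta X\,\cdot\,)$ takes values within $L^{O(1)}/(U_1U_2)$ of integers. Hence $q\theta X$ is within $L^{O(1)}$ of the dual lattice $X(\fq^2)^\vee$. The exponents here do not depend on $D$ or $A$. For large $D$ this makes $\theta$ major, which proves \eqref{bil}.

(ii) \emph{If $\theta$ is not major and $D\ge B+2$, the sum with $\tilde\nu_e$ is small.} Truncate inclusion--exclusion as in step 0, and put $G(x)=\omega(x)p_e(\Log(Xx)/L)$. Only ideals $\fd$ prime to $\fq$ contribute. By Poisson summation, the term belonging to $\fd$ is at most
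$$\kappa^{-1}\frac{NX}{N(\fq\fd)}\sum_{\xi\in(\fq\fd)^\vee}\big|\hat G\big(X(\xi-\theta)\big)\big| .$$
The derivatives of $G$ are bounded. Distinct points of the lattices $X(\fq\fd)^\vee$, even for different $\fd$, are at least $y^{1/(2d)}$ apart. So, up to a negligible error, we need only consider $\xi$ with $|X(\xi-\theta)|\le L$, and there is at most one such $\xi$ for all $\fd$ together.

This $\xi$ lies in $(\fq\fd)^\vee$ exactly when $\fd$ is divisible by $\fd_0=\{u\in\CO:u\xi\in\fq^\vee\}$. As $\theta$ is not major, $N\fd_0>L^D$. Hence $\kappa^{-1}\sum_{\fd_0\mid\fd\mid\fW}1/N\fd\ll L^{2-D}$, which suffices.

(iii) \emph{If $\theta$ is major, the two sums agree.} The function $\ee(\theta_0u)$ is periodic modulo $\fm=q\fq^2$, and $N\fm\le Q$. Both sums are supported on classes prime to $\fm$, and $\phi(\fm)/\phi(\fq)$ of these lie above $u_0$. Also $\phi(\fq)\gg N\fq$. Put $G(x)=\omega(x/X)\ee(\theta_1x)$. It suffices to show that, on each such class $u_1$, the sums of $G\nu_e$ and of $G\tilde\nu_e$ both equal
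\begin{equation}\label{major}
\frac1{\phi(\fm)}\Big(\int G(x)\,p_e(\Log x/L)\,dx+O(L^{-B}NX)\Big).
\end{equation}
For $\tilde\nu_e$ this follows from \eqref{sieve}. The $O(1)$ primes which divide $\fm$ but not $\fW$ change the main term only by a factor $1+O(L^{-\infty})$.

For $\nu_e$, write $G(x)N(x/X)=\int W(\eta)\eta(x)\,d\eta$. Integration by parts gives $W(\eta)\ll(1+|\eta|/L^D)^{-d-1}$. The sum in question is
$$\frac{c^{-1}L^r\,NX}{\phi(\fm)}\sum_{\chi\bmod\fm}\bar\chi(u_1)\int W(\eta)\,\hat\pi_e(\chi\eta)^g\,d\eta .$$
If the primitive character $\chi^*$ induces $\chi$, then $\hat\pi_e(\chi\eta)=\hat\pi_e^0(\chi^*\eta)+O(y^{-1/3})$. So Lemma \ref{large} gives $\sum_{\chi\bmod\fm}|\hat\pi_e(\chi\eta)|^{2j_0}\ll L$.

No $\chi^*$ is exceptional. Indeed, an exceptional conductor shares with $\fq$ only primes of $S_0$. If it divided $\fm$, its norm would be $O(L^{dD})$, which is too small.

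For $|\eta|\le L^A$ we thus have $\hat\pi_e(\chi\eta)\ll L^{-A}$ if $\chi$ is non-principal. For principal $\chi$, \eqref{mits} gives $\hat\pi_e(\chi\eta)=\hat\lambda_e(\eta)+O(L^{-\infty})$. Now use $g>2j_0$ and the bounds
$$\int|W|\ll L^{dD},\qquad\int_{|\eta|>L^A}|W|\ll L^{(d+1)D-A}.$$
They show that the sum over $\chi$ equals $\int W\hat\lambda_e^{\,g}\,d\eta+O(L^{(d+1)D+1-A})$. Since $\lambda_e^{*g}=L^{-r}p_e(\Log x/L)\,d^\times x$, we obtain \eqref{major} for $A\ge(d+1)D+B+r+1$.
\end{proof}

4. \emph{The coefficients.} Take $B=E+2l+1$. Put $H=y^{3g/(4d)}$, so that $\Log H=gLt_0$, and set
$$p(s)=\prod_ep_e(gt_0+s_e),\qquad\mathfrak S=\kappa^{-E}\prod_{\fp\mid\fW,\ \fp\notin T}\ \prod_{j=1}^{m+1}\Big(1-\frac j{N\fp}\Big).$$
We have $\mathfrak S\asymp1$, because $1+\dots+(m+1)=E$, the set $T$ has bounded size, and $T$ contains the primes of norm at most $m+1$. For $\psi\in C_c^\infty(\CU)$ define
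$$\Psi_\psi(z)=\frac{\prod_e\big(c^{-1}L^rNz_e\big)}{\delta_\alpha\,\mathfrak S\,H^{d(m+2)}}\sum_{\substack{a\in\CO^{m+2}\\ a_e=\alpha_ez_e\ \text{for all }e}}\psi(a/H).$$
Every configuration in this sum is $S$-integral.

\begin{claim}\label{claim}
Fix $\psi$. Let $M$ be a set consisting of $2l$ slots of each edge, and prescribe any possible values $z_M$ in these slots. Let $A_e$ be $\alpha_e$ times the product of the prescribed values on $e$, and put $\tau=(\Log A_e/L)_e$. Then
$$\EE(\Psi_\psi\mid z_M)=\int_\CU\psi(a)\,p\big(s(a)/L-\tau\big)\,da+O(L^{-2l-1}).$$
Moreover, $|\tau|$ is bounded independently of $k$ and $y$.
\end{claim}

\begin{proof}
The last assertion follows from the bounds in step 1. By the definition of $\nu_e$,
\begin{equation}\label{cond}
\EE(\Psi_\psi\mid z_M)=\frac1{\delta\,\mathfrak S\,H^{d(m+2)}}\sum_{a\in\CO^{m+2}}\psi(a/H)\prod_e\nu_e(a_e/A_e),
\end{equation}
where $\delta=\delta_\alpha\prod_eN(A_e/\alpha_e)^{-1}$.

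Let $T'$ be the union of $T$ and the prescribed primes, and put $\fQ=\prod_e(A_e)\prod_{\fp\in T'}\fp$. This is a product of at most $C_0$ primes of $S$. Divide the sum into classes modulo $\fQ$. A class can contribute only if it satisfies \eqref{local} and $A_e\mid a_e$ for all $e$. Each prescribed prime lies outside $T$ and belongs to just one edge, by the choice of the $\gamma_e$. So these classes have total density $\delta$.

Call such a class \emph{exact} if every $a_e/A_e$ is prime to $T'$. The prescribed primes have norm greater than $y^{1/2}$, so all but a proportion $O(y^{-1/2})$ of these classes are exact. Put $U=H^d/N\fQ$. Within a class each $a_i$ takes $O(U)$ values. A class therefore contributes $O(L^EU^{m+2})$ to the sum, and the inexact classes are negligible.

On an exact class we replace $\nu_e$ by $\tilde\nu_e$, one edge $e=(i,j)$ at a time. Insert a factor $\omega(a_e/H)$ which is $1$ on the support of $\psi(a/H)$, and restrict each point to a ball of radius $O(H)$. Separate the variables in $\psi$ by Fourier inversion. After all points except $a_i$ and $a_j$ have been fixed, the error has the form
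$$O(L^{E-1})\cdot\sum_{a_i,a_j}c_1(a_i)\,c_2(a_j)\,G(a_j-a_i).$$
Here $c_1$ and $c_2$ are bounded and supported on $O(U)$ points. The function $G(u)$ is $\omega(u/H)(\nu_e-\tilde\nu_e)(u/A_e)$, restricted to one class modulo $\fQ$.

Lemma \ref{fourier}, with $\fq=\fQ/A_e$ and $X=H/A_e$, bounds the Fourier transform of $G$ by $O(L^{-B}U)$. By Plancherel's theorem and Cauchy--Schwarz, the sum over $a_i,a_j$ is $O(L^{-B}U^2)$. The total error on the class is therefore $O(L^{E-B}U^{m+2})$.

After these replacements, we are sifting for the $a$ whose points are distinct modulo each $\fp\mid\fW$ outside $T$. By \eqref{sieve}, each exact class contributes
$$U^{m+2}\Big(\mathfrak S\int\psi(a)\,p\big(s(a)/L-\tau\big)\,da+O(L^{E-B})\Big).$$
There are $\delta\,(N\fQ)^{m+2}(1+O(y^{-1/2}))$ exact classes. Substitution in \eqref{cond} proves the claim.
\end{proof}

5. \emph{Conclusion.} We now choose $\psi$ so that the partial sums in Claim \ref{claim} are nearly constant.

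As $k\to\infty$, the function $\tilde p(s)=g^{rE/2}p(\sqrt g\,s)$ tends uniformly, with all its derivatives, to a non-degenerate Gaussian density $\Gamma$. This follows from Fourier inversion and dominated convergence, since $|\hat\gamma_e(\xi)|\le(1+\varepsilon|\xi|^2)^{-1}$ for some $\varepsilon>0$.

Let $\mathcal D$ run over the differential operators with constant coefficients and order at most $2l$. Then $\mathcal D\Gamma/\Gamma$ runs over all polynomials of degree at most $2l$. So the map sending $\mathcal D$ to the $2l$-jet of $\mathcal D\Gamma$ at $0$ is bijective. For large $k$ the same holds with $\tilde p$ in place of $\Gamma$, and the inverse is bounded. Solve for the jet of the constant $1$, and undo the scaling. We obtain $\mathcal D=\sum_{|\beta|\le2l}D_\beta\partial^\beta$ such that
\begin{equation}\label{flat}
|(\mathcal Dp)(-\tau)-1|\le C_1k^{-l-1/2}
\end{equation}
for all $\tau$ occurring in the claim, with $C_1$ independent of $k$.

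The $f_i$ are independent over the logarithms. So there are functions $\psi_{j,\beta}\in C_c^\infty(\CU)$ such that
$$\int\psi_{j,\beta}\,f_i\,s^{\beta'}da=\beta!\,\delta_{ij}\,\delta_{\beta\beta'}\qquad(|\beta|,|\beta'|\le2l).$$
Put $\psi_j=\sum_\beta D_\beta L^{|\beta|}\psi_{j,\beta}$ and $\Psi_{ij}=\Psi_{f_i\psi_j}$. Apply the claim to each of the fixed functions $f_i\psi_{j,\beta}$, and expand $p(s/L-\tau)$ to order $2l$ in $s/L$. Both error terms are $O(L^{-2l-1})$, and they are multiplied by $O(L^{2l})$. Hence
$$\EE(\Psi_{ij}\mid z_M)=\delta_{ij}\,(\mathcal Dp)(-\tau)+O(1/L).$$
For $y$ large in terms of $k$, \eqref{flat} now gives
\begin{equation}\label{marg}
\big|\EE(\Psi_{ij}\mid z_M)-\delta_{ij}\big|\le2C_1k^{-l-1/2}.
\end{equation}

On the other hand, consider a configuration with $a_e=\alpha_ez_e$ for all $e$. The elements $x_i$ and $1-x_i$ define the point $(X,Y)+\zeta(z)$ of $V_S^{2m}$, and $f_i(a)=f_i(a/H)$. So \eqref{rel} implies that
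\begin{equation}\label{zero}
\sum_i\Psi_{ij}(z)\,R_i(z)=0\qquad\text{for all $j$ and $z$.}
\end{equation}

In additive notation, $\zeta(z)$ is a sum of vectors each depending on one slot. Since $\deg P_i\le l$, the function $R_i$ is a sum of functions of at most $l$ slots. Its Hoeffding decomposition therefore has the form
$$R_i=\sum_{|K|\le l}R_{i,K},$$
where $R_{i,K}$ depends only on the slots in $K$, and the summands are orthogonal in $L^2$. The union of any two of these sets $K$ lies in a set $M$ as in the claim. So \eqref{zero} and \eqref{marg} yield
$$0=\sum_{i,j}\EE(\Psi_{ij}R_iR_j)\ \ge\ \sum_i\|R_i\|_2^2-2C_1k^{-l-1/2}\Big(\sum_{i,K}\|R_{i,K}\|_2\Big)^2 .$$
There are at most $C_2k^l$ pairs $(i,K)$, with $C_2$ independent of $k$. By Cauchy--Schwarz and orthogonality, the right side is at least
$$\big(1-2C_1C_2k^{-1/2}\big)\sum_i\|R_i\|_2^2 .$$
We fix $k$ so large that the first factor is positive. Then every $R_i$ is zero, which proves \eqref{goal} and the theorem. \qed

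\end{document}
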